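\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand\R{{\mathbb R}}
\newcommand\Tma{T_{\mathrm{max}}}
\newcommand\Df{{\mathcal D}}
\newcommand\Bo{{\mathcal B}}
\newcommand\En{{\mathcal E}}
\newcommand\Ha{{\mathcal H}}
\newcommand\Ss{{\mathcal S}^s}
\newcommand\Step[1]{\medskip\noindent{\sc Step~#1.}\quad}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The critical blowup alternative]{The critical blowup alternative and weak-strong uniqueness for the defocusing energy-supercritical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $iu_t+\Delta u=|u|^\alpha u$ in $\R^N$ when $s=\frac N2-\frac2\alpha>1$. We prove that an $H^s$ solution either scatters, or else its $\dot H^s$ norm tends to infinity at the maximal existence time, and not merely along a sequence. We also prove that $H^s$ solutions are unique and stable among suitable weak solutions of finite energy. The results hold without symmetry for a range of powers containing the cubic and quintic equations, and for all even $\alpha$ in the radial case.
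\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge3$. This paper deals with the defocusing equation
\begin{equation}\label{NLS}\tag{NLS}
\begin{cases} iu_t+\Delta u=|u|^\alpha u,\\ u(0)=\varphi,\end{cases}
\end{equation}
in $\R^N$, in the energy-supercritical case
\begin{equation}\label{fS}
s:=\frac N2-\frac2\alpha>1 .
\end{equation}
We always assume that
\begin{equation}\label{fA}
\alpha\ge2,\qquad\text{and}\qquad \alpha\text{ is an even integer or }s<\alpha+1 .
\end{equation}
(For $N=3,4$ this follows from~\eqref{fS}.) The scaling of the equation preserves the $\dot H^s$ norm. The conserved mass $\|u\|_{L^2}^2$ and energy
\[
E(u)=\int_{\R^N}\frac12|\nabla u|^2+\frac1{\alpha+2}|u|^{\alpha+2}
\]
only control $u$ in the space $X=H^1(\R^N)\cap L^{\alpha+2}(\R^N)$.

Problem~\eqref{NLS} is locally well posed in the critical space $H^s$, see Cazenave and Weissler~\cite{CW}, Killip and Visan~\cite{KV}, and, for $s=2$, Cazenave, Fang and Han~\cite{CFH}. The maximal existence time $\Tma$ can be finite, see Merle, Rapha\"el, Rodnianski and Szeftel~\cite{MRRS}, and Buck, Carballeira, G\'omez-Serrano and Shi~\cite{BCGS}. In a subcritical space, the local theory shows that the norm of $u(t)$ tends to infinity as $t\uparrow\Tma<\infty$. In the critical space it only shows that a space-time norm is infinite, as in~\cite[Theorem~1.1~(iv)]{CFH}. In several cases it is known that $\limsup_{t\uparrow\Tma}\|u(t)\|_{\dot H^s}=\infty$ unless $u$ scatters. See Killip and Visan~\cite{KV}, Miao, Murphy and Zheng~\cite{MMZ}, Dodson, Miao, Murphy and Zheng~\cite{DMMZ}, Bulut~\cite{Bulut}. These results rely on control of the critical norm at all times.

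On the other hand, every $\varphi\in X$ gives rise to a global weak solution (Strauss~\cite{Strauss}). A weak solution satisfying the energy inequality coincides with a smooth solution having the same initial value, see Struwe~\cite{Struwe}, D'Ancona~\cite{DAncona}. At the critical regularity, the known uniqueness results for $s>1$ compare two solutions that both belong to the critical space, see~\cite{CFH} and Chen, Shen and Zhang~\cite{CSZ}.

Our main result is as follows. Strong solutions and suitable weak solutions are defined in Section~\ref{sPrelim}. The latter are weak solutions with a local balance of momentum, and the usual approximation procedure produces one for every $\varphi\in X$ (Lemma~\ref{eExist}). We write
\[
\En(w)=\|w\|_{H^1}^2+\|w\|_{L^{\alpha+2}}^{\alpha+2}.
\]

\begin{thm}\label{eMain}
Assume~\eqref{fS} and~\eqref{fA}. Let $\varphi\in H^s(\R^N)$, and let $u$ be the strong solution of~\eqref{NLS} on its maximal interval $[0,\Tma)$. If
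\begin{equation}\label{fH}
(\alpha-2)s<N,
\end{equation}
then $u$ has the following properties.
\begin{enumerate}[{\rm (i)}]
\item\label{eMain:1} (Blowup alternative.) If $\Tma<\infty$, then $\|u(t)\|_{\dot H^s}\to\infty$ as $t\uparrow\Tma$. Moreover, $u(t)$ has a limit $u^*$ in $L^2$ as $t\uparrow\Tma$, and either $u^*\notin H^s$ or $E(u^*)<E(\varphi)$.

\item\label{eMain:2} (Scattering.) If $\Tma=\infty$, then either $\|u(t)\|_{\dot H^s}\to\infty$ or $e^{-it\Delta}u(t)$ converges in $H^s$, as $t\to\infty$.

\item\label{eMain:3} (Weak-strong uniqueness.) Let $T<\Tma$, and let $\widetilde u$ be a suitable weak solution on $[0,T]$ such that $E(\widetilde u(t))\le E(\widetilde u(0))$ for all $t$. If $\widetilde u(0)=\varphi$, then $\widetilde u=u$ on $[0,T]$.

\item\label{eMain:4} (Stability in the energy space.) Given $T<\Tma$ and $0<\beta<1-\frac1s$, there exist $\varepsilon,C>0$ such that
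\[
\sup_{0\le t\le T}\En(\widetilde u(t)-u(t))\le C\,\En(\widetilde u(0)-\varphi)^\beta
\]
for every suitable weak solution $\widetilde u$ on $[0,T]$ such that $E(\widetilde u(t))\le E(\widetilde u(0))$ for all $t$ and $\En(\widetilde u(0)-\varphi)\le\varepsilon$.
\end{enumerate}
If $\varphi$ and $\widetilde u$ are radial, then these properties hold without assumption~\eqref{fH}.
\end{thm}

Since $2s<N$, condition~\eqref{fH} holds whenever $\alpha\le4$. Thus no symmetry is needed for the cubic equation ($N\ge5$) and the quintic equation ($N\ge4$), in particular for the $H^2$-critical equation in dimensions $5$ and $6$. For $N=3$, \eqref{fH} means $\alpha<\frac{8+2\sqrt{10}}3$. In the radial case, the theorem covers every supercritical even $\alpha$ in every dimension, and every supercritical $\alpha$ if $N=3,4$.

To our knowledge, none of the four properties was known for any $s>1$, even for radial solutions of the cubic equation. The passage from the limit superior to the limit was made by Seregin~\cite{Seregin} for the Navier-Stokes equations, and by Duyckaerts and Roy~\cite{DR} and Duyckaerts and Yang~\cite{DY} for radial wave equations in $\R^3$. See also Merle and Rapha\"el~\cite{MR} for radial solutions of the focusing equation with $0<s<1$. We point out the limits of Theorem~\ref{eMain}. Unlike~\cite{KV}, it assumes finite mass. It gives no rate of divergence. It also leaves open the powers $\alpha<2$ (hence the $H^2$-critical equation for $N\ge7$), and nonradial solutions when~\eqref{fH} fails.

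The proof does not use concentration-compactness. All four properties follow from one stability estimate in $X$, Proposition~\ref{eStab}. For instance, suppose that $u(t_n)$ is bounded in $H^s$ and $t_n\uparrow\Tma<\infty$. Then $u(t_n)\to u^*$ in $X$, because $s>1$. Stability, applied backward in time, shows that $u$ is the strong solution through $u^*$, so that $u$ does not blow up.

To prove stability, we compare a weak solution with the low-frequency part $y$ of the strong solution. (Splittings of this kind go back to Calder\'on~\cite{Calderon}, and were applied to weak-strong uniqueness for the Navier-Stokes equations by Barker~\cite{Barker}.) We use the relative energy, as in~\cite{Struwe}. After rescaling, however, the time interval is arbitrarily long, and Gronwall's lemma cannot handle the terms of the form $|y||v|^{\alpha+1}$, where $v$ is the difference. We bound these terms globally in time by interpolating three estimates of $v$. The first is a Strichartz estimate with loss of derivatives. The second is a bilinear Morawetz estimate of the type found in~\cite{CKSTT,PV}. The third is an analogue of an inequality of Serre~\cite{Serre} for gas dynamics.

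Section~\ref{sPrelim} contains the definitions and some tools. The comparison with a function of frequency at most of order one is made in Section~\ref{sUnit}, and it is iterated over the scales in Section~\ref{sStab}. Theorem~\ref{eMain} is deduced in Section~\ref{sProof}. The analogue of Serre's inequality (Lemma~\ref{eMA}) is proved in the appendix.

\section{Notation and preliminary results}\label{sPrelim}

We set $\langle a,b\rangle=\re(\overline ab)$, $(a,b)=\int_{\R^N}\langle a,b\rangle$, $L=i\partial_t+\Delta$, $2^*=\frac{2N}{N-2}$, and
\[
f(w)=|w|^\alpha w,\quad F(w)=\frac{|w|^{\alpha+2}}{\alpha+2},\quad p(w)=2\langle f(w),w\rangle-4F(w)=2\alpha F(w).
\]
The real differential $f'(w)$ is symmetric for $\langle\cdot,\cdot\rangle$. When the time interval $I$ is understood, $L^qL^r$ stands for $L^q(I,L^r(\R^N))$ and $\iint$ for the integral over $I\times\R^N$. Since $s>1$, we have $H^{s'}\hookrightarrow X$ for some $s'<s$.

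The letters $K,M$ denote numbers in $2^{\mathbb Z}$. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We let $P_{\le K}$ be the Fourier multiplier $\chi(\xi/K)$, and $P_K=P_{\le K}-P_{\le K/2}$.

We set $\|w\|_S=\|w\|_{L^\infty L^2}+\|w\|_{L^2L^{2^*}}$. Strichartz's estimates~\cite{KT} state that
\begin{equation}\label{fStr}
\|w\|_S\lesssim\|w(t_0)\|_{L^2}+\|Lw\|_{L^1L^2+L^{q'}L^{r'}},\qquad q\ge2,\quad \frac2q+\frac Nr=\frac N2 .
\end{equation}
If $\widehat w$ is supported in $\{|\xi|\le2K\}$, then Bernstein's inequality gives
\begin{equation}\label{fBer}
\|w\|_{L^qL^r}\lesssim K^{\frac N2-\frac2q-\frac Nr}\|w\|_S,\qquad q\ge2,\quad\frac2q+\frac Nr\le\frac N2 .
\end{equation}
We also use the standard composition estimate
\begin{equation}\label{fComp}
\|f(w)\|_{\dot H^s}\lesssim\|w\|_{L^\infty}^\alpha\|w\|_{\dot H^s},
\end{equation}
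which holds under assumption~\eqref{fA}, see~\cite{NO} and~\cite[Chapter~5]{RS}.

Given a function $z$ on $I\times\R^N$, we set
\begin{equation}\label{fcK}
c_1=\|P_{\le1}z\|_S,\quad c_K=K^s\|P_Kz\|_S\ \ (K\ge2),\quad \|z\|_{\Ss(I)}^2=\sum_{K\ge1}c_K^2 .
\end{equation}
A \emph{strong solution} on $I$ is a solution $z\in C(I,H^s)$ of $Lz=f(z)$ whose $\Ss$ norm is finite on compact subintervals.

\begin{prop}\label{eLocal}
Let $\psi\in H^s$. There is a unique maximal strong solution with $z(0)=\psi$. It is defined on an open interval, and it conserves mass and energy. There also exist $T_0$ and a strong solution $z\in\Ss([T_0,\infty))$ such that $\|z(t)-e^{it\Delta}\psi\|_{H^s}\to0$ as $t\to\infty$. These solutions are radial if $\psi$ is.
\end{prop}

This is the classical local theory, see~\cite{CW} and~\cite[Sections~2--3]{KV}. Both solutions come from the same fixed-point argument, on an interval where $e^{it\Delta}\psi$ is small in $L_{t,x}^{\alpha(N+2)/2}$. That argument gives $(1-\Delta)^{s/2}f(z)\in L_{t,x}^{2(N+2)/(N+4)}$. The finiteness of the $\Ss$ norm follows by applying~\eqref{fStr} to each dyadic block and using the Littlewood-Paley inequality.

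Next, we set
\begin{gather*}
j(w)=2\im(\overline w\nabla w),\qquad \Sigma(w)=4\re(\nabla\overline w\otimes\nabla w),\\
\Bo(w)=\partial_tj(w)+\Div\Sigma(w)-\nabla\Delta|w|^2 .
\end{gather*}
For smooth $w$, a direct calculation gives
\begin{gather}
\partial_t|w|^2+\Div j(w)=2\im(\overline w\,Lw),\label{fMass}\\
\Bo(w)=4\langle Lw,\nabla w\rangle-2\nabla\langle Lw,w\rangle.\label{fMom}
\end{gather}
If $Lw=f(w)$, the right-hand side of~\eqref{fMom} equals $-\nabla p(w)$.

\begin{defn}\label{eSuit}
Let $I$ be a compact interval. A \emph{defect} is a symmetric, nonnegative matrix $\Df$ of finite measures on $I\times\R^N$. A \emph{suitable weak solution} on $I$ is a weakly continuous function $u:I\to X$ such that, for some defect $\Df$,
\[
Lu=f(u),\qquad \Bo(u)+\nabla p(u)+\Div\Df=0
\]
in the sense of distributions.
\end{defn}

Such a function belongs to $L^\infty(I,X)\cap W^{1,\infty}(I,X^*)$, hence to $C^{1/2}(I,L^2)$. The notion is invariant under scaling and under $u(t)\mapsto\overline u(-t)$.

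\begin{lem}\label{eExist}
Strong solutions are suitable weak solutions on compact intervals. Moreover, given $\varphi\in X$ and $T>0$, there is a suitable weak solution on $[0,T]$ with $u(0)=\varphi$ and $E(u(t))\le E(\varphi)$ for all $t$. It can be chosen radial if $\varphi$ is radial.
\end{lem}

\begin{proof}
By regularization, \eqref{fMom} holds if $w\in L^\infty H^1$ and $Lw\in L^1L^2$. For $(q,r)=(\alpha+1,2\alpha+2)$, the exponent of $K$ in~\eqref{fBer} is $\frac{\alpha s}{\alpha+1}<s$, so that
\begin{equation}\label{fL1L2}
\|z\|_{L^{\alpha+1}L^{2\alpha+2}}\lesssim\|z\|_{\Ss}.
\end{equation}
Thus $f(z)\in L^1L^2$ for a strong solution $z$, and the first statement holds with $\Df=0$.

Next, let $f_n(w)=\min\{|w|,n\}^\alpha w$, let $F_n$ be its potential, and let $p_n=2\langle f_n,w\rangle-4F_n$. Then $F_n\le F$, $0\le p_n\le2\alpha F_n$ and $|w||f_n|\le(\alpha+2)F_n$. Since $f_n$ is Lipschitz, the equation $Lu_n=f_n(u_n)$ has a global $H^1$ solution with $u_n(0)=\varphi$, which conserves its mass and energy. It satisfies $\Bo(u_n)+\nabla p_n(u_n)=0$. Along a subsequence, $u_n(t)\rightharpoonup u(t)$ in $H^1$ for all $t$, and $u_n\to u$ a.e.\ and in $C([0,T],L^2_{\mathrm{loc}})$. The bound on $|u_n||f_n(u_n)|$ makes $f_n(u_n)$ locally equi-integrable, so $Lu=f(u)$. By Fatou's lemma, $E(u(t))\le E(\varphi)$. Finally, $|u_n|^2\to|u|^2$ and $j(u_n)\to j(u)$ as distributions. By weak lower semicontinuity and Fatou's lemma, any weak limit of $\Sigma(u_n)+p_n(u_n)\mathrm{Id}$ exceeds $\Sigma(u)+p(u)\mathrm{Id}$ by a defect.
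\end{proof}

The last tool is proved in the appendix. We set $k_K(x)=\pi^{-N/2}K^Ne^{-K^2|x|^2}$.

\begin{lem}\label{eMA}
Let $I$ be a compact interval, $v\in L^\infty(I,H^1)$, and let $\Df$ be a defect. Let $q,\varpi,\sigma,g\in L^1(I\times\R^N)$ with $q\ge0$, and suppose that
\begin{equation}\label{fBal}
\partial_t|v|^2+\Div j(v)=\sigma,\qquad \Bo(v)+\nabla(q+\varpi)+\Div\Df=g .
\end{equation}
Set $B=\|v\|_{L^\infty H^1}^2+\iint(|\sigma|+|\varpi|+|g|)$. Then
\[
\iint(k_K*|v|^2)^{\frac1N}\,(k_K*q)\le CKB^{1+\frac1N}
\]
for all $K\ge1$, where $C$ depends only on $N$.
\end{lem}

\section{Stability at frequency one}\label{sUnit}

From now on, we assume either that~\eqref{fH} holds, or that the functions $u,y,z$ below are radial. The purpose of this section is the following estimate. Its constants do not depend on the length of the time interval.

\begin{prop}\label{eUnit}
Given $A\ge1$, there exist $\delta\in(0,1)$ and $C_1$ with the following property. Let $u$ be a suitable weak solution on $I=[t_0,t_1]$ with $E(u(t))\le E_0$ for all $t\in I$. Let $y\in C^1(I,L^2)$, with $\widehat y$ supported in $\{|\xi|\le2\}$, and set $R=f(y)-Ly$. Suppose that
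\begin{equation}\label{fHy}
\|y\|_{L^\infty\dot H^s}\le A,\qquad\|y\|_{L^\alpha L^\infty}\le1,\qquad\|R\|_{L^1H^s}\le\delta .
\end{equation}
Set $v=u-y$ and $e(t)=\En(v(t))+E_0-E(u(t))$. If $e(t_0)\le\delta^2$, then
\[
\sup_{t\in I}e(t)+\|\,|v|^{\alpha+1}\|_{L^2L^1}\le C_1\delta^2 .
\]
\end{prop}

\begin{proof}
Implicit constants depend only on $N,\alpha,A$. We set $Y(t)=\|y(t)\|_{L^\infty}$ and $\eta=|y|+|\nabla y|+|\Delta y|$. Since $s<\frac N2$, Bernstein's inequality gives $\eta\lesssim Y\lesssim1$. The function
\[
Z(\tau)=\int_{t_0}^\tau\!\int_{\R^N}\eta|v|^{\alpha+1}+\|\,|v|^{\alpha+1}\|_{L^2((t_0,\tau),L^1)}
\]
is finite and continuous, because $v\in L^\infty(I,X)$, and $Z(t_0)=0$. We show that
\begin{equation}\label{fBoot}
Z(t_1)\le\delta^2\quad\Longrightarrow\quad \sup_Ie\lesssim\delta^2\ \text{ and }\ Z(t_1)\lesssim\delta^{2+\frac1N}.
\end{equation}
For small $\delta$, the proposition follows by applying~\eqref{fBoot} on the intervals $[t_0,\tau]$ and using continuity. We therefore assume $Z(t_1)\le\delta^2$, and we write $v_K=P_Kv$ for $K\ge2$.

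\Step1 The relative energy. We set
\begin{gather*}
G=Lv=f(u)-f(y)+R,\qquad Q=f(u)-f(y)-f'(y)v,\\
\widetilde F=F(u)-F(y)-\langle f(y),v\rangle=\int_0^1\langle f(y+\theta v)-f(y),v\rangle\,d\theta .
\end{gather*}
We have the elementary inequalities
\begin{gather}
|f(y+v)-f(y)-f(v)|\lesssim|y|^\alpha|v|+|y||v|^\alpha,\qquad |Q|\lesssim|y|^{\alpha-1}|v|^2+|v|^{\alpha+1},\label{fEl1}\\
|v|^{\alpha+2}\lesssim\widetilde F\lesssim|v|^2+|v|^{\alpha+2}.\label{fEl2}
\end{gather}
By~\eqref{fEl2}, $e$ is comparable to
\[
\Ha=\|v\|_{L^2}^2+\int\Bigl(\frac12|\nabla v|^2+\widetilde F\Bigr)+E_0-E(u)
=\|v\|_{L^2}^2+E_0-E(y)-(E'(y),v),
\]
where $E'(y)=-\Delta y+f(y)\in C^1(I,X)$. The last expression is absolutely continuous in $t$. Using $iy_t=E'(y)-R$ and $iv_t=E'(u)-E'(y)+R$, we obtain
\[
\Ha'=2\im\int\overline vG+(Q,y_t)-(R,v_t).
\]
We substitute $y_t=i\Delta y-if(y)+iR$ and $v_t=i\Delta v-iG$. Since $\im(\overline vf(v))=0$, $(R,iR)=0$ and $H^s\hookrightarrow X$, it follows from~\eqref{fEl1} that
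\[
|\Ha'|\lesssim Y^\alpha\Ha+\int\eta|v|^{\alpha+1}+\|R\|_{H^s}(\Ha^{\frac12}+\Ha).
\]
Now $\Ha^{1/2}\le\delta+\Ha/\delta$, so~\eqref{fHy} and Gronwall's lemma yield
\begin{equation}\label{fEn}
\sup_Ie\lesssim\delta^2 .
\end{equation}

\Step2 The balance laws. We claim that $v$ satisfies~\eqref{fBal}, where $\Df$ is the defect of $u$, $q=p(v)$, and
\begin{equation}\label{fSrc}
\iint(|\sigma|+|\varpi|+|g|)\lesssim\delta^2,\qquad \varpi\ge-\frac12p(v)-CY^\alpha|v|^2 .
\end{equation}
Identity~\eqref{fMass} holds for $v$ by regularization, so $\sigma=2\im(\overline vG)$. Since $y$ is smooth in $x$, identity~\eqref{fMom} holds for $y$, and its polarized form holds for the pair $(u,y)$. Expanding $\Bo(u-y)$ and using Definition~\ref{eSuit}, we find
\[
\Bo(v)+\Div\Df=4\nabla F(u)-4\langle f(u),\nabla y\rangle-4\langle Ly,\nabla v\rangle-2\nabla\langle G,v\rangle .
\]
We insert $F(u)=\widetilde F+F(y)+\langle f(y),v\rangle$ and $Ly=f(y)-R$. This gives~\eqref{fBal} with
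\[
\varpi=2\langle f(u)-f(y),v\rangle-4\widetilde F-p(v),\qquad
g=-4\langle Q,\nabla y\rangle+2\langle R,\nabla v\rangle-2\langle\nabla R,v\rangle .
\]
By~\eqref{fEl1}, $|\varpi|\lesssim|y|^\alpha|v|^2+|y||v|^{\alpha+1}$, and
\[
|\sigma|+|g|\lesssim Y^\alpha|v|^2+\eta|v|^{\alpha+1}+(|R|+|\nabla R|)(|v|+|\nabla v|).
\]
Thus~\eqref{fSrc} follows from~\eqref{fHy}, \eqref{fEn}, the bound on $Z$, and Young's inequality.

\Step3 Two space-time estimates. Since $|G|\lesssim Y^\alpha|v|+|R|+|v|^{\alpha+1}$, we can write $G=G_1+G_2$ with $\|G_1\|_{L^1L^2}\lesssim\delta$ and $\|G_2\|_{L^2L^1}\lesssim\delta^2$. The norm of $P_{\le K}$ from $L^1$ to $L^{\frac{2N}{N+2}}$ is at most $CK^{\frac N2-1}$. Hence~\eqref{fStr} gives
\begin{equation}\label{fLoss}
\|P_{\le K}v\|_S\lesssim K^{\frac N2-1}\delta,\qquad K\ge1.
\end{equation}
In particular,
\begin{equation}\label{fI1}
\iint|v_K|^{2+\frac4N}\le\|v_K\|_{L^2L^{2^*}}^2\|v_K\|_{L^\infty L^2}^{\frac4N}\lesssim K^{N-2}\delta^{2+\frac4N}.
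\end{equation}
Next, let $(m,\gamma)=(N,1)$ if~\eqref{fH} holds, and $(m,\gamma)=(N-1,0)$ otherwise. We claim that
\begin{equation}\label{fI2}
\iint|v_K|^{\alpha+2+\frac2m}\lesssim K^\gamma\delta^{2+\frac2m}.
\end{equation}
In the first case, Jensen's inequality gives
\[
|k_K*v|^{\alpha+2+\frac2N}\le(k_K*|v|^2)^{\frac1N}(k_K*|v|^{\alpha+2}).
\]
Moreover, $v_K$ is the convolution of $k_K*v$ with a kernel whose $L^1$ norm is independent of $K$. Thus~\eqref{fI2} follows from Lemma~\ref{eMA}, \eqref{fEn} and~\eqref{fSrc}.

In the second case $v$ is radial, and we argue as Lin and Strauss~\cite{LS}. For $r>0$, the function $\phi_r=(r^2+|x|^2)^{1/2}$ satisfies
\begin{equation}\label{fphi}
|\nabla\phi_r|\le1,\quad D^2\phi_r\ge\frac{r^2}{\phi_r^3}\mathrm{Id},\quad\frac{N-1}{\phi_r}\le\Delta\phi_r\le\frac N{\phi_r},\quad\Delta^2\phi_r\le0 .
\end{equation}
We test the second equation in~\eqref{fBal} with $\nabla\phi_r$. (All densities in~\eqref{fBal} are integrable, so test functions that are bounded with their derivatives are allowed.) Letting $r\downarrow0$ and using~\eqref{fSrc} and Hardy's inequality, we get
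\[
\iint\frac{|v|^{\alpha+2}}{|x|}\lesssim\delta^2+\iint Y^\alpha\frac{|v|^2}{|x|}\lesssim\delta^2 .
\]
Since $|x|^{\frac{N-1}2}|v|\lesssim\|v\|_{H^1}\lesssim\delta$ for radial functions, \eqref{fI2} follows.

\Step4 A bilinear estimate. We have $y=\sum_{M\le2}y_M$, where $y_M=P_My$. We set
\[
\eta_M=|y_M|+|\nabla y_M|+|\Delta y_M|,\qquad e_K=K^2|v_K|^2+|v_K|^{\alpha+2},
\]
and we prove that
\begin{equation}\label{fI3}
\eta_M\lesssim M^{\frac2\alpha},\qquad\iint\eta_M^2\,e_K\lesssim M^{\frac4\alpha-1}\delta^2,\qquad M\le2\le K.
\end{equation}
The first inequality is Bernstein's. For the second one, let $L\psi=0$, with $\|\psi\|_{L^2}=1$ and $\widehat\psi$ supported in $\{|\xi|\le2M\}$. Let $\rho,j,\Sigma$ denote $|v|^2,j(v),\Sigma(v)$ at the point $x$, and let $\rho',j',\Sigma'$ denote the same quantities for $\psi$ at the point $x'$. We let $\phi=\phi_{1/M}$, evaluated at $x-x'$, and
\[
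V(t)=\int_{\R^{2N}}\nabla\phi\cdot(\rho'j-\rho j')\,dx\,dx' .
\]
Then $|V|\lesssim\delta^2$. By~\eqref{fBal}, and by~\eqref{fMass}--\eqref{fMom} for $\psi$,
\begin{multline*}
V'=\int_{\R^{2N}}D^2\phi:(\Theta+\rho'\Df)-2\rho\rho'\Delta^2\phi\\
+\rho'(p(v)+\varpi)\Delta\phi+\nabla\phi\cdot(\rho'g-\sigma j')
\end{multline*}
as distributions in $t$, where $\Theta=\rho'\Sigma+\rho\Sigma'-j\otimes j'-j'\otimes j$. For $\xi\in\R^N$,
\[
\Theta\xi\cdot\xi\ge4\bigl(|\psi|\,|\xi\cdot\nabla v|-|v|\,|\xi\cdot\nabla\psi|\bigr)^2 .
\]
Hence $\Theta\ge0$ and $\tr\Theta\ge2\rho'|\nabla v|^2-4\rho|\nabla\psi|^2$. By~\eqref{fphi}, $\Delta\phi\lesssim1$ everywhere, and $D^2\phi\gtrsim M\,\mathrm{Id}$ if $|x-x'|\le1/M$. We integrate in time and use~\eqref{fSrc}. Setting $\mathfrak e=|\nabla v|^2+|v|^{\alpha+2}$, we obtain
\[
M\int_I\int_{|x-x'|\le\frac1M}|\psi(x')|^2\mathfrak e(x)\lesssim\delta^2+\delta^2\int_I\sup_x\|\nabla\psi\|_{L^2(B(x,1/M))}^2\,dt\lesssim\delta^2 .
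\]
Here we used $\|\nabla\psi\|_{L^2(B(x,1/M))}\lesssim M^{-1}\|\nabla\psi\|_{L^{2^*}}\lesssim\|\psi\|_{L^{2^*}}$ and~\eqref{fStr}. The same bound holds for all space translates of $\psi$. Since $\psi=P_{\le2M}\psi$, we have
\[
|\psi(x)|^2\lesssim M^N\int(1+M|x-x'|)^{-N-1}|\psi(x')|^2dx' .
\]
Covering $\R^N$ by balls of radius $1/M$, we deduce that $\iint|\psi|^2\mathfrak e\lesssim M^{N-1}\delta^2$.

By Jensen's inequality, $e_K$ is at most the convolution of $\mathfrak e$ with a kernel of bounded $L^1$ norm. Translating $\psi$ once more, and dropping its normalization, we get
\[
\|\psi\,e_K^{1/2}\|_{L^2L^2}\lesssim M^{\frac{N-1}2}\delta\,\|\psi(t_0)\|_{L^2}.
\]
Finally, $\|y_M(t_0)\|_{L^2}+\|Ly_M\|_{L^1L^2}\lesssim M^{-s}$ by~\eqref{fComp} and~\eqref{fHy}, and the same is true of $\nabla y_M$ and $\Delta y_M$. Duhamel's formula and Minkowski's inequality now give~\eqref{fI3}, because $N-1-2s=\frac4\alpha-1$.

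\Step5 Interpolation. We set $\theta_0=\frac12$ if $\alpha<4$. If $\alpha\ge4$, we choose $\theta_0<\frac2\alpha$ sufficiently close to $\frac2\alpha$. In both cases $\theta_0\le\frac12$ and $\theta_0<\frac2\alpha$. We claim that there exists $\nu>0$ such that, for $\theta\in\{\frac12,\theta_0\}$, $K\ge2$ and any function $\omega\ge0$,
\begin{equation}\label{fInt}
\iint\omega\,e_K\lesssim\delta^2\quad\Longrightarrow\quad\iint\omega^\theta|v_K|^{\alpha+1}\lesssim K^{-\nu}\delta^{2+\frac1N}.
\end{equation}
Suppose that $a_1,\dots,a_4\ge0$ satisfy $a_1+a_2=\theta$, $a_3+a_4=1-\theta$ and
\begin{equation}\label{fExp}
\alpha a_1+\Bigl(\alpha+\frac2m-\frac4N\Bigr)a_4=1+\frac{2(1-\theta)}m .
\end{equation}
Then
\[
\omega^\theta|v_K|^{\alpha+1}=(\omega|v_K|^2)^{a_1}(\omega|v_K|^{\alpha+2})^{a_2}\bigl(|v_K|^{\alpha+2+\frac2m}\bigr)^{a_3}\bigl(|v_K|^{2+\frac4N}\bigr)^{a_4}.
\]
By H\"older's inequality, \eqref{fI1} and~\eqref{fI2}, the integral of this function is at most $CK^{-\mu}\delta^{2+\frac1N}$, where
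\[
\mu=2a_1-\gamma a_3-(N-2)a_4 .
\]
It remains to choose the exponents so that $\mu>0$.

Suppose first that $\alpha\theta\ge1+\frac{2(1-\theta)}m$. Since $m\ge2$, this holds for both values of $\theta$ when $\alpha\ge4$. We take $a_4=0$, and~\eqref{fExp} determines $a_1\in(0,\theta]$. If $\gamma=0$, then $\mu>0$. If $\gamma=1$, then $m=N$ and
\[
\mu=\frac2{N\alpha}\bigl(N-\alpha(1-\theta)s\bigr).
\]
For $\theta=\frac12$ this is positive, since $\alpha s=(\alpha-2)s+2s<2N$ by~\eqref{fH}. For $\theta$ close to $\frac2\alpha$ it is also positive, again by~\eqref{fH}.

In the remaining case, $\theta=\frac12$ and $2\le\alpha<2+\frac2m$. We take $a_1=\frac12$. Then~\eqref{fExp} gives
\[
0<a_4\le\frac1{2m+2-4m/N}<\frac1{2(N-2)},
\]
so that $\mu\ge\frac12-(N-2)a_4>0$. This proves~\eqref{fInt}.

\Step6 Conclusion. We apply~\eqref{fInt} with $\theta=\frac12$ and $\omega=h(t)^2$, where $\|h\|_{L^2(I)}=1$. This is allowed by~\eqref{fEn}, and it gives, by duality,
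\[
\|\,|v_K|^{\alpha+1}\|_{L^2L^1}\lesssim K^{-\nu}\delta^{2+\frac1N}.
\]
Next we take $\theta=\theta_0$ and $\omega=M^{1-\frac4\alpha}\eta_M^2$. This is allowed by~\eqref{fI3}, which also shows that $\eta_M\lesssim M^{\frac2\alpha-\theta_0}\omega^{\theta_0}$. Summing over $M\le2$, we obtain
\[
\iint\eta|v_K|^{\alpha+1}\lesssim K^{-\nu}\delta^{2+\frac1N}.
\]
For the low frequencies, \eqref{fBer} and~\eqref{fLoss} give $\|P_{\le1}v\|_{L^qL^{\alpha+1}}\lesssim\delta$ for $q=\frac{\alpha(\alpha+1)}{\alpha-1}$ and $q=2\alpha+2$. Since $\|\eta\|_{L^\alpha L^\infty}\lesssim1$, it follows that
\[
\iint\eta|P_{\le1}v|^{\alpha+1}+\|\,|P_{\le1}v|^{\alpha+1}\|_{L^2L^1}\lesssim\delta^{\alpha+1}\le\delta^3 .
\]
Each of the two terms in $Z(t_1)$ is the power $\alpha+1$ of a seminorm of $v$. Summing over $K$, we conclude that $Z(t_1)\lesssim\delta^{2+\frac1N}$. This proves~\eqref{fBoot}.
\end{proof}

\section{Stability in the energy space}\label{sStab}

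We now pass from Proposition~\ref{eUnit} to an arbitrary strong solution.

\begin{prop}\label{eStab}
Let $z$ be a strong solution on an interval $I$, bounded or not, with $\|z\|_{\Ss(I)}<\infty$, and let $0<\beta<1-\frac1s$. There exist $\varepsilon,C>0$ with the following property. Let $u$ be a suitable weak solution on a compact interval $I'\subset I$ with $E(u(t))\le E_0$ for all $t\in I'$, and set
\[
d(t)=\En(u(t)-z(t))+E_0-E(u(t)).
\]
If $d(t_0)\le\varepsilon$ for some $t_0\in I'$, then $d(t)\le Cd(t_0)^\beta$ for all $t\in I'$.
\end{prop}

\begin{proof}
By time reversal, we may assume that $t_0=\min I'$. We let $A=1+\|z\|_{L^\infty\dot H^s}$, and we fix $\delta$ and $C_1$ as in Proposition~\ref{eUnit}. Constants may depend on $z$, but not on $u$ or $I'$. For dyadic $\Lambda\ge1$, we set
\begin{equation}\label{fScal}
w^\Lambda(t,x)=\Lambda^{-\frac2\alpha}w(\Lambda^{-2}t,\Lambda^{-1}x).
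\end{equation}
This rescaling preserves the $L^\alpha L^\infty$ and $L^\infty\dot H^s$ norms. It transforms $d$ into
\[
d_\Lambda=\Lambda^{2s}\|u-z\|_{L^2}^2+\Lambda^{2s-2}\bigl(\|\nabla(u-z)\|_{L^2}^2+\|u-z\|_{L^{\alpha+2}}^{\alpha+2}+E_0-E(u)\bigr).
\]

\Step1 We show that there exist $\kappa,c,C_2,\Lambda_*>0$ such that, if $\Lambda\ge\Lambda_*$ and $J=[\tau,\tau']\subset I'$, then
\begin{equation}\label{fOne}
\int_J\|P_{\le\Lambda}z\|_{L^\infty}^\alpha\le\kappa\ \text{ and }\ d_\Lambda(\tau)\le c\quad\Longrightarrow\quad\sup_Jd_\Lambda\le C_2 .
\end{equation}
We work on $\Lambda^2J$, and we set $y=P_{\le1}z^\Lambda$ and $w=z^\Lambda-y$. With the notation~\eqref{fcK}, it follows from scaling and~\eqref{fL1L2} that
\[
\|w\|_{L^\infty H^s}+\|w\|_{L^{\alpha+1}L^{2\alpha+2}}\lesssim\epsilon_\Lambda:=\Bigl(\sum_{K>\Lambda}c_K^2\Bigr)^{\frac12},
\]
and $\epsilon_\Lambda\to0$ as $\Lambda\to\infty$. We have
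\[
R=f(y)-Ly=(1-P_{\le1})f(y)+P_{\le1}\bigl(f(y)-f(y+w)\bigr).
\]
We use~\eqref{fComp} for the first term, and $|f(y+w)-f(y)|\lesssim|y|^\alpha|w|+|w|^{\alpha+1}$ for the second one. This gives
\[
\|R\|_{L^1H^s}\lesssim\|f(y)\|_{L^1\dot H^s}+\|f(y+w)-f(y)\|_{L^1L^2}\lesssim\kappa+\epsilon_\Lambda^{\alpha+1}.
\]
Let $c=2^{-\alpha-2}\delta^2$. We choose $\kappa\le1$ small and $\Lambda_*$ large, so that~\eqref{fHy} holds and $\sup_t\En(w(t))\le c$. Note that $\En(w_1+w_2)\le2^{\alpha+1}(\En(w_1)+\En(w_2))$. Therefore Proposition~\ref{eUnit} applies to $u^\Lambda$ and $y$, and it yields~\eqref{fOne} with $C_2=2^{\alpha+1}(C_1\delta^2+c)$.

\Step2 Let $z_1=P_{\le1}z$, $z_K=P_Kz$ for $K\ge2$, and $h_\Lambda=\sum_{1\le K\le\Lambda}\|z_K\|_{L^\infty}$. We show that
\begin{equation}\label{fLog}
\int_Ih_\Lambda^\alpha=o(\log\Lambda)\quad\text{as }\Lambda\to\infty .
\end{equation}
If $\alpha=2$, then $\|h_\Lambda\|_{L^2}\lesssim\sum_{K\le\Lambda}c_K$ by~\eqref{fBer}. This is $o(\sqrt{\log\Lambda})$, because $(c_K)\in\ell^2$. If $\alpha>2$, let $b(t)=\sup_KK^s\|z_K(t)\|_{L^{2^*}}$, so that $b\in L^2(I)$. By Bernstein's inequality,
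\[
h_\Lambda\lesssim\sum_K\min\{K^{\frac2\alpha},K^{\frac2\alpha-1}b\}\lesssim b^{\frac2\alpha},
\]
and the integral in~\eqref{fLog} is bounded.

\Step3 Iteration. Since $s>1$, we can fix a dyadic $\Gamma\ge2$ with $\Gamma^{2-2s}C_2\le c$. Given $\Lambda$, we split $I'$ into consecutive intervals $J_0,\dots,J_n$ such that $\int_{J_k}h_\Lambda^\alpha\le\kappa$ and $n\le\kappa^{-1}\int_Ih_\Lambda^\alpha$. We set $\Lambda_k=\Gamma^{-k}\Lambda$. By~\eqref{fLog}, there exists $\Lambda^*$, depending only on $z$ and $\beta$, such that
\[
\Lambda_n\ge\Lambda^{\frac{\beta s}{s-1}}\ge\Lambda_*\qquad\text{if }\Lambda\ge\Lambda^* .
\]
Suppose that $\Lambda\ge\Lambda^*$ and $\Lambda^{2s}d(t_0)\le c$. Then $d_{\Lambda_0}(t_0)\le c$. Moreover, $\|P_{\le\Lambda_k}z\|_{L^\infty}\le h_\Lambda$ and $d_{\Lambda_{k+1}}\le\Gamma^{2-2s}d_{\Lambda_k}$. By~\eqref{fOne} and induction on $k$, we have $d_{\Lambda_k}\le C_2$ and $d_{\Lambda_{k+1}}\le c$ on $J_k$, for $0\le k\le n$. Hence
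\[
\sup_{I'}d\le C_2\Lambda_n^{2-2s}\le C_2\Lambda^{-2s\beta}.
\]
We set $\varepsilon=c(\Lambda^*)^{-2s}$. If $0<d(t_0)\le\varepsilon$, the result follows by taking the largest dyadic $\Lambda$ with $\Lambda^{2s}d(t_0)\le c$. If $d(t_0)=0$, it follows by letting $\Lambda\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{eMain}}\label{sProof}

Properties~\eqref{eMain:3} and~\eqref{eMain:4} follow from Proposition~\ref{eStab}, applied on $[0,T]$ to the strong solution $u$ and the weak solution $\widetilde u$, with $t_0=0$ and $E_0=E(\widetilde u(0))$.

For the other two properties, $u$ plays the role of the weak solution, which Lemma~\ref{eExist} allows. We use the following observation. Let $z$ be a strong solution on $[T_0,\Tma)$ with finite $\Ss$ norm, where $0\le T_0<\Tma$, and let $t_n\uparrow\Tma$. Then
\begin{equation}\label{fBack}
\|u(t_n)-z(t_n)\|_X\to0\quad\Longrightarrow\quad u=z\ \text{ on }[T_0,\Tma).
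\end{equation}
Indeed, we apply Proposition~\ref{eStab} with $I'=[T_0,t_n]$, $t_0=t_n$ and $E_0=E(\varphi)$, and we let $n\to\infty$.

We prove property~\eqref{eMain:1}. Suppose that $\Tma<\infty$. By the conservation laws, $u$ is bounded in $X$ and $u_t$ is bounded in $X^*$. Thus $u(t)$ converges to some $u^*$ as $t\uparrow\Tma$, strongly in $L^2$ and weakly in $X$, and $E(u^*)\le E(\varphi)$. Assume by contradiction that
\begin{equation}\label{fContra}
u^*\in H^s\quad\text{and}\quad E(u^*)=E(\varphi).
\end{equation}
Then both terms of the energy converge, so $u(t)\to u^*$ in $X$ by uniform convexity. Proposition~\ref{eLocal} provides a strong solution $z$ in a neighborhood of $\Tma$ with $z(\Tma)=u^*$. By~\eqref{fBack}, $u=z$ to the left of $\Tma$. Hence $u$ can be continued beyond $\Tma$, which is absurd. Therefore~\eqref{fContra} is false. Now, if $u(t_n)$ were bounded in $\dot H^s$ for some sequence $t_n\uparrow\Tma$, then $u^*\in H^s$. By interpolation, $u(t_n)\to u^*$ in $H^{s'}$ for all $s'<s$, hence in $X$. This would imply~\eqref{fContra}, and~\eqref{eMain:1} follows.

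It remains to prove property~\eqref{eMain:2}. Suppose that $\Tma=\infty$ and that $u(t_n)$ is bounded in $\dot H^s$ for some sequence $t_n\to\infty$. Since $s>1$, the rescaling~\eqref{fScal} with a small $\Lambda>0$ makes $\En(u^\Lambda(0))$ as small as we wish. We apply Proposition~\ref{eUnit} to $u^\Lambda$ with $y=0$, on arbitrarily long intervals. It shows that $f(u)\in L^2((0,\infty),L^1)$. By~\eqref{fStr} and Bernstein's inequality, $P_{\le K}e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\infty$, for every $K$. Since $u$ is bounded in $H^1$, it follows that $e^{-it\Delta}u(t)$ has a limit $u_+$ in $L^2$.

The bound on $u(t_n)$ implies that $u_+\in H^s$, and that $u(t_n)-e^{it_n\Delta}u_+\to0$ in $H^{s'}$ for all $s'<s$, hence in $X$. By Proposition~\ref{eLocal}, there is a strong solution $z\in\Ss([T_0,\infty))$ with $z(t)-e^{it\Delta}u_+\to0$ in $H^s$. By~\eqref{fBack}, $u=z$ for large $t$. Thus $e^{-it\Delta}u(t)\to u_+$ in $H^s$, and the proof is complete.\qed

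\appendix
\section{Proof of Lemma~\ref{eMA}}

As in Serre~\cite{Serre}, we test the balance of momentum with the gradient of a solution of a Monge-Amp\`ere equation. Here this equation is solved at each fixed time, which gives a sign to the term $\nabla\Delta|v|^2$. The sign comes from differentiating the equation twice, a computation used in optimal transport by Caffarelli~\cite{Caffarelli} and Kolesnikov~\cite{Kolesnikov}.

We need the following result of Li~\cite{Li} (see also~\cite{CL}). Let $\rho>0$ be a smooth function on a flat $N$-dimensional torus, with mean value $c^N$, $c>0$. Then there is a unique smooth $\phi$ with mean value zero such that
\begin{equation}\label{fMA}
H:=c\,\mathrm{Id}+D^2\phi>0,\qquad\det H=\rho .
\end{equation}

\Step1 We remove the source of mass. Let $I=[t_0,t_1]$, $k=k_K$, $\psi(t)=e^{it\Delta}\sqrt k$ and $U(w)=(|w|^2,j(w),\Sigma(w))$. We write $\sigma=\sigma_+-\sigma_-$ and define
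\begin{multline*}
(\rho,j,\Sigma)=k*U(v)+(0,0,k*\Df)\\
+\int_t^{t_1}U(\psi(t-\tau))*\sigma_+(\tau)\,d\tau+\int_{t_0}^tU(\psi(t-\tau))*\sigma_-(\tau)\,d\tau .
\end{multline*}
We have $L\psi=0$, $|\psi(0)|^2=k$ and $j(\psi(0))=0$. Hence~\eqref{fMass}, \eqref{fMom} and~\eqref{fBal} give
\begin{equation}\label{fSys}
\rho_t+\Div j=0,\qquad j_t+\Div(\Sigma-D^2\rho)+\nabla P=h,
\end{equation}
where $P=k*q$ and $h=k*g-\nabla k*\varpi$. The mass $\mathfrak m=\int\rho$ is constant in time, and $\mathfrak m\le B$. We may assume $\mathfrak m>0$. Then $\rho>0$ everywhere, since $\rho$ is a superposition of Gaussians. As $\|j(\psi(t))\|_{L^1}+\|\nabla k\|_{L^1}\lesssim K$, we have
\begin{equation}\label{fBud}
\|j\|_{L^\infty L^1}+\|h\|_{L^1L^1}\lesssim KB .
\end{equation}
For $\xi\in\R^N$ and $a,b\in\R$,
\begin{equation}\label{fPos}
\Sigma\xi\cdot\xi-2a\,j\cdot\xi-2b\,\nabla\rho\cdot\xi+(a^2+b^2)\rho\ge0 .
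\end{equation}
Indeed, this expression is linear in $(\rho,j,\Sigma)$, and for the triple $U(w)$ it equals $|2\xi\cdot\nabla w-(b+ia)w|^2$. Since $\rho\ge k*|v|^2$, it suffices by~\eqref{fBud} to prove that
\begin{equation}\label{fGoal}
\iint\rho^{\frac1N}P\le\mathfrak m^{\frac1N}\bigl(2\|j\|_{L^\infty L^1}+\|h\|_{L^1L^1}\bigr).
\end{equation}
Convolution in time, on a slightly smaller interval, preserves~\eqref{fSys} and~\eqref{fPos}. By Fatou's lemma, we may thus assume that all the functions are smooth, with integrable derivatives.

\Step2 We prove~\eqref{fGoal}. Given $\ell>0$, we replace each function by the sum of its translates by $\ell\mathbb Z^N$, without changing the notation. Then~\eqref{fSys} and~\eqref{fPos} hold on the torus $\mathbb T=\R^N/\ell\mathbb Z^N$. Minimizing~\eqref{fPos} in $a,b$, we see that
\begin{equation}\label{fPos2}
\Sigma-D^2\rho\ge\rho^{-1}j\otimes j-\rho\,D^2\log\rho .
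\end{equation}
Let $\phi(t)$ solve~\eqref{fMA}, with $c=\mathfrak m^{1/N}/\ell$. It is smooth in $t$ by the implicit function theorem. Since $\phi$ is periodic and $\partial_i^2\phi\ge-c$, we have $|\partial_i\phi|\le c\ell=\mathfrak m^{1/N}$. By~\eqref{fSys} and~\eqref{fPos2},
\begin{equation}\label{fVir}
\frac d{dt}\int_{\mathbb T}\nabla\phi\cdot j\ge W_1+W_2+\int_{\mathbb T}\bigl(P\tr H+\nabla\phi\cdot h-c(\tr\Sigma+NP)\bigr),
\end{equation}
where
\[
W_1=\int_{\mathbb T}\bigl(\nabla\phi_t\cdot j+\rho^{-1}Hj\cdot j\bigr),\qquad W_2=-\int_{\mathbb T}\rho\,H:D^2\log\rho .
\]
We show that $W_1,W_2\ge0$. The cofactor matrix $\rho H^{-1}$ is divergence free. Differentiating~\eqref{fMA} in time, we therefore get $\Div(\rho H^{-1}\nabla\phi_t)=-\Div j$. Hence
\[
W_0:=\int_{\mathbb T}\rho H^{-1}\nabla\phi_t\cdot\nabla\phi_t=-\int_{\mathbb T}\nabla\phi_t\cdot j\le W_0^{\frac12}\Bigl(\int_{\mathbb T}\rho^{-1}Hj\cdot j\Bigr)^{\frac12},
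\]
which implies $W_1\ge0$. Next, write $H^{-1}=(H^{ab})$ and sum over repeated indices. Differentiating $\log\rho=\log\det H$ twice, we obtain
\[
\partial_{kl}\log\rho=H^{ab}\partial_{ab}H_{kl}-\tr\bigl(H^{-1}\partial_kH\,H^{-1}\partial_lH\bigr).
\]
After an integration by parts,
\[
W_2=\int_{\mathbb T}\rho H^{ab}\partial_aH_{kl}\,\partial_bH_{kl}+\int_{\mathbb T}\rho H_{kl}\tr\bigl(H^{-1}\partial_kH\,H^{-1}\partial_lH\bigr).
\]
In an orthonormal basis that diagonalizes $H$ at a given point, both integrands are sums of squares with positive coefficients. Thus $W_2\ge0$.

Finally, $\tr H\ge N\rho^{1/N}$. We integrate~\eqref{fVir} in time and return to the functions on $\R^N$. Since periodization increases $\rho$, we obtain
\[
N\iint\rho^{\frac1N}P\le\sqrt N\,\mathfrak m^{\frac1N}\bigl(2\|j\|_{L^\infty L^1}+\|h\|_{L^1L^1}\bigr)+\frac{\mathfrak m^{\frac1N}}\ell\iint(\tr\Sigma+NP).
\]
Estimate~\eqref{fGoal} follows by letting $\ell\to\infty$.\qed

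\end{document}
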